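\documentclass[12pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{conjecture*}{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\geo}{\mathrm{geo}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
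\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Ranks in solvable extensions of $\F_q(t)$]{On the ranks of abelian varieties in solvable extensions of global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite solvable group, let $q$ be a fixed large prime power of suitable characteristic, and let $A$ be an abelian variety over $\F_q(t)$ satisfying two monodromy conditions. Let $\rho$ be an irreducible representation of $G$ whose image has a nontrivial normal subgroup of odd order. We prove that for $100\%$ of $G$-extensions, ordered by the degree of the branch locus, the twist of the $L$-function of $A$ by $\rho$ vanishes at the center only to the order forced by its functional equation. This gives the minimalist conjecture for solvable extensions of odd degree. In particular, if $|G|$ is odd, the rank of $A$ does not grow in $100\%$ of $G$-extensions. The proof combines Smith's method, the Riemann hypothesis for curves, and homological stability for Hurwitz spaces.
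\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K=\F_q(t)$, let $\Gamma$ be its absolute Galois group, and let $\Gamma^{\geo}$ be the subgroup fixing $\overline{\F}_q$. Let $G$ be a nontrivial finite group. For a continuous homomorphism $\varphi:\Gamma\to G$, let $\deg\varphi$ be the sum of the degrees of the places where $\varphi$ ramifies, and let $L^\varphi$ be the fixed field of its kernel. Put
\[
\FF_n(G):=\{\varphi:\Gamma\to G \mid \varphi(\Gamma^{\geo})=G,\ \deg\varphi\le n\}.
\]
Fix an abelian variety $A/K$ of dimension $g$.

\begin{question}\label{question}
What is $\rank A(L^\varphi)-\rank A(K)$ for a typical $\varphi\in\FF_n(G)$, when $q$ is fixed and $n\to\infty$?
\end{question}

Park \cite{Par22} asked this for elliptic curves and Kummer extensions $K(\sqrt[p]{f})$ of prime degree, ordered by $\deg f$. He showed that the Selmer groups of the first descent follow the Poonen--Rains distribution. It follows that the rank is unchanged for a positive proportion of $f$, with a lower bound that approaches $1/2$ as $p$ grows. For odd $p$ the true proportion should be $1$, and a first descent cannot detect this.

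The expected answer is stated in terms of $L$-functions. For an irreducible complex representation $\rho$ of $G$, put
\[
r(\rho,\varphi):=\ord_{s=1}L(A\otimes(\rho\circ\varphi),s).
\]
By Tate's inequality, the multiplicity of $\rho$ in $A(L^\varphi)\otimes\mathbb{C}$ is at most $r(\rho,\varphi)$. If $\rho$ is orthogonal, the sign of the functional equation determines the parity of $r(\rho,\varphi)$. Put $r_{\min}(\rho,\varphi)=1$ if $\rho$ is orthogonal and this sign is $-1$, and put $r_{\min}(\rho,\varphi)=0$ otherwise. The following is the form taken here by the conjectures of Goldfeld, of Katz and Sarnak, and of David, Fearnley and Kisilevsky \cite{DFK07}.

\begin{conjecture*}[Minimalist conjecture]
If $A$ has absolutely irreducible geometric monodromy and $\rho$ is nontrivial, then $r(\rho,\varphi)=r_{\min}(\rho,\varphi)$ for $100\%$ of $\varphi$.
\end{conjecture*}

\begin{theorem}[Main Theorem]\label{main}
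Let $G$ be a finite solvable group and let $g\ge1$. There are constants $q_0,\alpha>0$, depending only on $G$ and $g$, with the following property. Let $A/\F_q(t)$ be an abelian variety of dimension $g$, and assume:
\begin{enumerate}
\item $q\ge q_0$, and $q$ is coprime to $|G|$ and to $|\mathrm{GL}_{2g}(\F_\ell)|$ for every prime $\ell$ dividing $|G|$.
\item For every odd prime $\ell$ dividing $|G|$, the group $\Gamma^{\geo}$ acts absolutely irreducibly on $V_\ell A$.
\item For every odd prime $\ell$ dividing $|G|$, some element of $\Gamma^{\geo}$ acts on $A[\ell]$ as $-1$.
\end{enumerate}
Let $\rho$ be an irreducible representation of $G$ such that $\rho(G)$ has a nontrivial normal subgroup of odd order. Then, as $n\to\infty$,
\[
\PP\big[\,r(\rho,\varphi)\ne r_{\min}(\rho,\varphi)\ \big|\ \varphi\in\FF_n(G)\big]=O_{A,G,q}(n^{-\alpha}).
\]
\end{theorem}

\begin{remark}
For a non-isotrivial elliptic curve, condition (2) is a consequence of Igusa's theorem \cite{Igu59}. Condition (3) holds if the mod $\ell$ image contains $\mathrm{SL}_2(\F_\ell)$, as assumed in \cite{Par22}. For any $A$, it holds after a quadratic twist ramified at a place of good reduction. We assume nothing about roots of unity in $\F_q$ or about the reduction of $\rho$ modulo $\ell$.
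\end{remark}

The theorem answers Question \ref{question} for every group of odd order, and more generally for solvable extensions of odd degree that need not be Galois.

\begin{corollary}
Let $G$ be a nontrivial group of odd order, and assume (1)--(3). Then
\[
\PP\big[\rank A(L^\varphi)=\rank A(K)\ \big|\ \varphi\in\FF_n(G)\big]=1-O(n^{-\alpha}).
\]
The same holds for analytic ranks.
\end{corollary}
\begin{proof}
The group $G$ is solvable by the Feit--Thompson theorem, and none of its nontrivial irreducible representations is self-dual.
\end{proof}

\begin{corollary}
Let $G\subset S_d$ be solvable and transitive, with $d\ge3$ odd and with point stabilizer $U$. Assume (1)--(3), and let $L\subset L^\varphi$ be the fixed field of $U$. Outside a proportion $O(n^{-\alpha})$ of $\FF_n(G)$,
\[
\rank A(L)-\rank A(K)\ \le\ \ord_{s=1}\frac{L(A/L,s)}{L(A/K,s)}\ =\ \sum_{\rho\neq1}\dim(\rho^{U})\,r_{\min}(\rho,\varphi).
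\]
For instance, the rank grows by at most one in $100\%$ of $S_3$-cubic extensions.
\end{corollary}
\begin{proof}
Let $\rho\ne1$ be irreducible with $\rho^U\ne0$. A normal $2$-subgroup of $\rho(G)$ lies in the odd index subgroup $\rho(U)$. It therefore has a nonzero fixed vector, so it is trivial. Hence a minimal normal subgroup of $\rho(G)$ has odd order, and Theorem \ref{main} applies to $\rho$.
\end{proof}

\begin{remark}
The theorem does not cover non-solvable groups, or representations such as quadratic characters whose image has no nontrivial normal subgroup of odd order. We do not determine the distribution of the signs, and we do not construct rational points when $r(\rho,\varphi)=1$.
\end{remark}

\section{Remarks and Outlines}

\subsection{Key Ingredients}
\begin{enumerate}
\item \textbf{Homological stability} (Theorem \ref{LL}). This gives the order of magnitude of $\#\FF_n(G)$, and shows that the relevant class groups almost always have $\ell$-rank $O(\log n)$. It is the only input that needs $q$ to be large.
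\item \textbf{The Riemann hypothesis} (Theorem \ref{cheb}). Places of degree $\sqrt n$ equidistribute in the extensions we use, although their conductors have degree about $n$. So our estimates are uniform as the residual representation varies.
\item \textbf{Higher descent on grids} (Proposition \ref{step}). We equidistribute the obstructions to lifting a Selmer class through a number of descents proportional to $\log n$.
\end{enumerate}

\subsection{Outline of the proof}
Let $N$ be a minimal normal subgroup of $\rho(G)$ of odd order. It is an elementary abelian $\ell$-group. Changing $\varphi$ by a cocycle with values in $N$ does not change the semisimplification of $\rho\circ\varphi$ modulo $\ell$.
\begin{enumerate}
\item \textbf{Passing to $\rho(G)$.} Such a change need not lift to $G$. In Section \ref{sec:lifts} we bound the number of lifts by a product of local weights, losing only a small power of $n$ on average.
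\item \textbf{Grids.} In Section \ref{sec:grids} we divide the $\rho(G)$-extensions into product sets, by moving branch points of large degree whose inertia lies in $N$.
\item \textbf{Lifting a cocycle.} The residual representation is usually reducible. In Section \ref{sec:local} we therefore work in the lattice spanned by the values of a cocycle, filtered by the augmentation ideal of $N$. Every invariant \emph{symmetric} form on this lattice gives obstructions that equidistribute.
\item \textbf{Removing the Selmer group.} In Section \ref{sec:global} we apply this to $m$ classes at once. There are about $m^2$ symmetric forms, and their effect outweighs the $n^{O(m)}$ choices of classes. Only a single class for an orthogonal $\rho$ admits no such form. A last application, to a non-split self-extension, excludes Jordan blocks of Frobenius.
\end{enumerate}

\subsection{Relevant works}
\begin{itemize}
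\item Klagsbrun, Mazur and Rubin \cite{KMR14}, Park \cite{Par22}, and Keliher and Park \cite{KP26} study the first descent in cyclic twist families of prime order.
\item Smith \cite{Smi22,Smi25} controls $\ell^\infty$-Selmer groups in degree $\ell$ twist families over number fields. A proof of Goldfeld's conjecture over $\Q$ has since been announced in \cite{OA26}. Koymans, Pagano and Shusterman \cite{KPS26} extend Smith's method to prove $100\%$ non-vanishing of imaginary quadratic Dirichlet $L$-functions over $\F_q(t)$ for $q\equiv1\bmod 8$. In these works the twisting group is cyclic and the residual module is fixed.
\item For quadratic twists over function fields, Ellenberg and Landesman \cite{EL23} use homological stability to obtain the minimalist conjecture when $n\to\infty$ and then $q\to\infty$. For fixed $q$ this leaves a positive proportion undecided.
\item For non-abelian $G$, Lemke Oliver and Thorne \cite{LOT21} construct many extensions in which the rank grows, and Pathak and Ray \cite{PR24} construct many in which it does not. See also \cite{MR18,FN26} on diophantine stability. I know of no earlier density one theorem in the literature for the full family of $G$-extensions with $G$ non-abelian.
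\end{itemize}
Several devices below are borrowed. Grids, completion of cubes and governing extensions are due to Smith \cite{Smi22}. Repeated Cauchy--Schwarz is used in this setting in \cite{KPS26}, where it is credited to Koymans and Smith. Our obstruction is a Cassels--Tate pairing in the sense of Morgan and Smith \cite{MS21}. Counting lifts through an abelian kernel by global duality follows Alberts and O'Dorney \cite{AO21}.

\section{Effective theorems}

From now on $q,G,A,\rho$ are as in Theorem \ref{main}, and $n$ is large. Implied constants may depend on these data, as may the constant $C$, which changes from line to line. Let $\Sigma$ consist of $\infty$ and the places of bad reduction of $A$. We write $\Gamma_u$ for a decomposition group at a place $u$, and $\Gamma_S$ for the largest quotient of $\Gamma$ unramified outside $S$. The Tate dual of a module $M$ is $M^*$, and $\ee(x)=e^{2\pi ix}$.

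We use local and global duality as in \cite{NSW08}. This includes the Greenberg--Wiles formula: for a finite module $M$ of order prime to $q$, with local conditions $\mathcal L_u$ that are unramified almost everywhere,
\begin{equation}\label{GW}
\frac{|\Sel_{\mathcal L}(M)|}{|\Sel_{\mathcal L^\perp}(M^*)|}=\frac{|H^0(K,M)|}{|H^0(K,M^*)|}\prod_u\frac{|\mathcal L_u|}{|H^0(K_u,M)|}.
\end{equation}

\subsection{Effective Chebotarev density theorem}
The next statement follows from \cite[Proposition 6.4.8]{FJ08} and the Riemann--Hurwitz formula.

\begin{theorem}\label{cheb}
Let $K\subset K'\subset\Omega$, with $\Omega/K'$ Galois and $\Omega/K$ tame. Suppose that $[\Omega:K]$ and the degree of the branch locus are at most $D$, where $D\ge2$. Let $d\ge C\log D$, with $\F_{q^d}$ containing the constants of $K'$. For a class function $\xi$ on $\Gal(\Omega/K')$ with $|\xi|\le1$, the following averages differ by $O(D^Cq^{-d/2})$:
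\begin{itemize}
\item the average of $\xi(\Fr_\pp)$ over unramified primes $\pp$ of $K'$ with residue field $\F_{q^d}$;
\item the average of $\xi$ over the elements acting on constants by $x\mapsto x^{q^d}$.
\end{itemize}
\end{theorem}

\subsection{Counting extensions}
Let $G'$ be a nontrivial finite group of order prime to $q$. Let $b(G')$ be the number of orbits of $q$-th powering on its nontrivial conjugacy classes, and write $b=b(G)$. Fix a generator of tame inertia. For a class $\mathcal C$, let $n_{\mathcal C}(\varphi)$ be the number of geometric branch points in $\mathbb A^1$ with monodromy in $\mathcal C$. This number is constant on each orbit.

\begin{theorem}[Landesman--Levy]\label{LL}
Suppose that $q$ is large in terms of $G'$.
\begin{enumerate}
\item There are $O(q^nn^C)$ homomorphisms $\Gamma\to G'$ of degree at most $n$.
\item $\#\FF_n(G')\gg q^nn^{b(G')-1}$.
\item Uniformly in $(n_{\mathcal C})$, there are $O(q^{\sum n_{\mathcal C}})$ homomorphisms with $\varphi(\Gamma^{\geo})=G'$ and with $n_{\mathcal C}(\varphi)=n_{\mathcal C}$ for all $\mathcal C$.
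\end{enumerate}
\end{theorem}
\begin{proof}
Parts (1) and (2) follow from the counts by reduced discriminant, for connected and for geometrically connected covers, in \cite[\S1.1 and \S10]{LL25}. See also \cite{San25}.

For (3), \cite[Theorem 1.4.1]{LL25} states that $H_i$ of the Hurwitz space of connected covers with invariants $(n_{\mathcal C})$ is independent of any one $n_{\mathcal C}$ once $n_{\mathcal C}\ge C(i+1)$. A Hurwitz space with $m$ branch points has total Betti number at most $(2|G'|)^m$. Hence $\dim H_i\le C^{i+1}$ for all $(n_{\mathcal C})$. The Betti numbers over $\overline\F_q$ are the same, by the comparison for \'etale covers of configuration space in \cite[\S7]{EVW16}. Each $\varphi$ gives an $\F_q$-point of the quotient stack by $G'$. The trace formula and Deligne's bounds give $O(q^m\sum_iC^{i+1}q^{-i/2})=O(q^m)$ such points, where $m=\sum n_{\mathcal C}$.
\end{proof}

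\subsection{The box inequality}
For $x^0,x^1\in X_1\times\dots\times X_m$ and $\omega\in\{0,1\}^m$, put $x^\omega=(x_i^{\omega_i})_i$. Let $\Phi,\Phi_1,\dots,\Phi_m$ be complex functions bounded by $1$ on this finite product, with $\Phi_i$ independent of $x_i$. Applying Cauchy--Schwarz $m$ times gives the standard inequality
\begin{equation}\label{box}
\Big|\EE_x\,\Phi(x)\prod_i\Phi_i(x)\Big|^{2^m}\le \EE_{x^0,x^1}\prod_{|\omega|\text{ even}}\Phi(x^\omega)\prod_{|\omega|\text{ odd}}\overline{\Phi(x^\omega)}.
\end{equation}

\section{Partitions of the set of extensions}

The goal of this section is to reduce Theorem \ref{main} to a statement about product sets of primes.

\subsection{Regular homomorphisms}
Put $H=\rho(G)$. Fix a minimal normal subgroup $N\subset H$ of odd order $\ell^v$. Choose surjections
\[
G=G_{j_1}\to G_{j_1-1}\to\dots\to G_0=1
\]
such that each $N_j=\ker(G_j\to G_{j-1})$ is a minimal normal subgroup, and such that $G_{j_0}=H$ and $N_{j_0}=N$ for some $j_0$. Each $N_j$ is an irreducible $\F_{\ell_j}[G_{j-1}]$-module for a prime $\ell_j$. For $\varphi:\Gamma\to G_j$, write $\varphi^-$ for its projection to $G_{j-1}$.

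Let $\delta\in(0,1/4)$ be a small constant, chosen at the end of the paper, and let $C_0$ be a large constant independent of $\delta$.

\begin{definition}
The homomorphism to $G_0$ is regular. For $j\ge1$, a homomorphism $\varphi:\Gamma\to G_j$ is \emph{regular} if $\varphi^-$ is regular and:
\begin{enumerate}
\item $\deg\varphi\le n$, and $\varphi$ ramifies at no more than $C_0\log n$ places;
\item the field $F=L^{\varphi^-}(A[\ell_j],\mu_{\ell_j})$ satisfies $\dim\Pic(F)/\ell_j\le C_0\log n$;
\item some place of degree at least $n^{1-\delta}$ ramifies in $\varphi$ but not in $\varphi^-$.
\end{enumerate}
\end{definition}

By (3) and induction, the inertia groups at places outside $\Sigma$ generate $G_j$ under a regular $\varphi$. Thus $L^\varphi$ has group $G_j$ and is linearly disjoint from every extension unramified outside $\Sigma$.

\begin{proposition}\label{regular}
All but $O(q^nn^{b-1-\delta/2})$ elements of $\FF_n(G)$ are regular.
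\end{proposition}
\begin{proof}
Fix a prime $\ell'$ dividing $|G|$. Let $R(\varphi)$ count the $\F_{\ell'}$-valued Galois characters of $L^\varphi(A[\ell'],\mu_{\ell'})$ that are unramified outside $\Sigma$ and the branch locus of $\varphi$. A pair consisting of $\varphi$ and such a character is encoded by a homomorphism $\Gamma\to\F_{\ell'}\wr\Delta$ of degree at most $n+O(1)$, where $\Delta\subset G\times\mathrm{GL}_{2g}(\F_{\ell'})\times\F_{\ell'}^\times$. These finitely many groups have order prime to $q$. We choose $q_0$ so that Theorem \ref{LL} applies to all of them and to $G$.

It follows that $\sum_\varphi R(\varphi)\ll q^nn^C$, so $R(\varphi)\le n^{C+1}$ with $O(q^n/n)$ exceptions. Unramified characters of a subfield restrict with bounded kernel, which gives condition (2). The $\ell'$-th roots of the monic irreducible polynomials at the ramified places give characters with only $O(1)$ independent relations, which gives condition (1).

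By Theorem \ref{LL}(3), only $O(q^nn^{b-1-\delta/2})$ homomorphisms have $n_{\mathcal C}\le n^{1-\delta/2}$ for some nontrivial class $\mathcal C$. For the remaining ones, condition (1) shows that every class occurs at a place of degree at least $n^{1-\delta}$. This gives condition (3) for all $j$.
\end{proof}

\subsection{Counting lifts}\label{sec:lifts}
\begin{definition}
A place $u\notin\Sigma$ is \emph{special} for a homomorphism $\Gamma_u\to H$ if the homomorphism is ramified with image in $N$, and $\Fr_u$ acts as $-1$ on $A[\ell]$ and trivially on $\mu_\ell$.
\end{definition}

Let $D$ be a set of positive integers. Call $\Gamma_u\to G$ \emph{allowed} unless $\deg u\in D$ and $u$ is special for its projection to $H$. For a ramified $\varphi:\Gamma_u\to G_j$, put
\[
w_u(\varphi)=\frac{|G_j|}{|G|}\cdot\#\{\text{allowed lifts of $\varphi$ to }G\}.
\]
Put $w_u(\varphi)=1$ if $\varphi$ is unramified, and $w(\varphi)=\prod_uw_u(\varphi|_{\Gamma_u})$ for global $\varphi$. Finally put
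\[
\lambda_j=\sum_{\deg u\le n}\frac{q^{-\deg u}}{|G|}\cdot\#\{\text{allowed }\Gamma_u\to G\text{, ramified in $G_j$ but not in }G_{j-1}\}.
\]

\begin{lemma}\label{layer}
Let $\varphi^-:\Gamma\to G_{j-1}$ be regular. Summing over its regular lifts $\varphi$ to $G_j$,
\[
\sum_\varphi w(\varphi)q^{-\deg\varphi}\ll(\log n)^Ce^{\lambda_j}\,w(\varphi^-)q^{-\deg\varphi^-}.
\]
If the sum is restricted to one value of $\deg\varphi$, the right side may be multiplied by $n^{\delta-1}$.
\end{lemma}
\begin{proof}
Each $\varphi$ has a newly ramified place $P$ of degree $d\ge n^{1-\delta}$. Fix $d$, the set $S$ of the other ramified places, and the $N_j$-conjugacy class of $\varphi|_{\Gamma_u}$ for each $u\in S$. We claim that the number of lifts with these data is
\begin{equation}\label{claim}
O\Big(\frac{q^d}{d}\prod_{u\in S}|H^0(K_u,N_j)|^{-1}\Big).
\end{equation}

Put $\mathcal D=H^1(\Gamma_S,N_j^*)$. Regularity gives $|\mathcal D|\le n^C$. The restriction of $\varphi$ to inertia at $P$ is a nonzero element $\nu\in N_j(-1)$. Two lifts differ by a cocycle in $N_j$. By \eqref{GW}, a given pair $(P,\nu)$ therefore arises from $O(|\mathcal D|\prod_{u\in S}|H^0(K_u,N_j)|^{-1})$ lifts. By reciprocity, all pairs that arise define the same functional $y\mapsto\langle\nu,y(\Fr_P)\rangle$ on $\mathcal D$.

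Let $U$ be the absolute Galois group of $F\overline\F_q$, with $F$ as in the definition of regularity. Multiplying $\Fr_P$ by $\sigma\in U$ adds $y\mapsto\langle\nu,y(\sigma)\rangle$ to the functional. If $\langle\nu,y(U)\rangle=0$, then the submodule $y(U)$ of the irreducible module $N_j^*$ is zero. Only $O(1)$ classes $y$ have this property, so the image of $U$ has bounded index in the dual of $\mathcal D$. By Theorem \ref{cheb}, $O(q^d/(d|\mathcal D|))$ pairs give any one functional. This proves \eqref{claim}.

An $N_j$-conjugacy class of local lifts has $|N_j|/|H^0(K_u,N_j)|$ members. Summing over the classes at $u\in S$ thus produces $|N_j|^{-1}\sum w_u$, the sum running over ramified local lifts. This equals $w_u(\varphi^-)$ if $\varphi^-$ is ramified at $u$. Otherwise call it $m_u$. Since $w_P=O(1)$, the sum in the lemma is
\[
\ll w(\varphi^-)q^{-\deg\varphi^-}\prod_{u}\big(1+m_uq^{-\deg u}\big)\sum_{n^{1-\delta}\le d\le n}\frac1d,
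\]
where $u$ runs over places of degree at most $n$ unramified in $\varphi^-$. If $\deg\varphi$ is fixed, then $S$ determines $d$, and the last sum is replaced by $n^{\delta-1}$.

Outside $\Sigma$, the number $m_u$ is a bounded function of $\deg u$ and of the Frobenius class in $L^{\varphi^-}(A[\ell],\mu_\ell)$. Its average over all possible values of $\varphi^-(\Fr_u)$ is the coefficient of $q^{-\deg u}$ in $\lambda_j$. Use Theorem \ref{cheb} and linear disjointness for $\deg u\ge C\log n$, and the trivial bound for the other places. The product is then $O((\log n)^Ce^{\lambda_j})$.
\end{proof}

A \emph{range} is an interval $(2^i,2^{i+1}]\subset[\sqrt n,n]$ with $i\in\Z$. For a small $\kappa>0$ put $r=\lfloor\kappa\log n\rfloor$. A regular $\varphi:\Gamma\to H$ is \emph{rich} if at least $r$ ranges contain the degree of a special place.

\begin{proposition}\label{weights}
There are $\kappa,\alpha_1>0$, depending only on $G$ and $g$, with $4^r\le n^{1/8}$, and a function $W\ge0$ on regular homomorphisms $\Gamma\to H$, such that:
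\begin{enumerate}
\item $\varphi$ has at most $W(\varphi)$ regular lifts to $G$, and $W(\varphi)\le n^Cq^{n-\deg\varphi}$;
\item $W(\varphi)$ depends only on $\deg\varphi$ and on $w(\varphi)$, formed with $D=\emptyset$;
\item the sum of $W$ is $O(q^nn^{b-1+2\delta})$;
\item the sum of $W$ over homomorphisms that are not rich is $O(q^nn^{b-1+2\delta-\alpha_1})$.
\end{enumerate}
\end{proposition}
\begin{proof}
First take $D=\emptyset$. A homomorphism $\Gamma_u\to G$ is a pair $(\sigma,\gamma)$ with $\gamma\sigma\gamma^{-1}=\sigma^{q^{\deg u}}$. The number of ramified ones is $|G|$ times the number of nontrivial classes fixed by $q^{\deg u}$-th powering. Hence $\sum_j\lambda_j=b\log n+O(1)$.

If $H=G$, put $W=1$. Otherwise put
\[
W(\varphi)=(\log n)^Cn^{\delta-1}\exp\Big(\sum_{j>j_0}\lambda_j\Big)\,q^{n-\deg\varphi}w(\varphi).
\]
Iterate Lemma \ref{layer}, using the fixed degree version at $j=j_1$ and summing over degrees up to $n$. This gives (1), (2) and (3).

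Now let $D$ be a union of ranges. This changes only $\lambda_{j_0}$ among the $\lambda_j$. By condition (3) of Theorem \ref{main}, for all large $d$ divisible by a suitable bounded integer, a positive proportion of the places of degree $d$ have $q^d\equiv1\bmod|G|$ and Frobenius $-1$ on $A[\ell]$. At such a place with $d\in D$, the pair $(\sigma,1)$ is not allowed if $\sigma$ lifts a nontrivial element of $N$. So each range in $D$ lowers $\lambda_{j_0}$ by at least some $\varkappa=\varkappa(G,g)>0$.

There are between $\frac12\log n$ and $\log n$ ranges. If $\varphi$ is not rich, it has no special place with degree in $D$, for some $D$ consisting of all but $r$ ranges. For small $\kappa$ there are at most $n^{\varkappa/8}$ such sets $D$. Repeating the proof of (3) with each of them saves a factor $n^{\varkappa/4}$. This proves (4) with $\alpha_1=\varkappa/8$.
\end{proof}

\subsection{Grids}\label{sec:grids}
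Let $\varphi:\Gamma\to H$ be rich, and put $F=L^{\varphi^-}(A[\ell],\mu_\ell)$. Let $\tau\in\Gal(F/K)$ be the central involution acting as $-1$ on $A[\ell]$ and trivially on $L^{\varphi^-}(\mu_\ell)$. Put
\[
K_0=F^\tau,\qquad\Pi=\F_\ell[\Gal(K_0/K)].
\]
Special places split completely in $K_0$. Fix a generator of $\mu_\ell$. For each prime $\pp$ of $K_0$ over a completely split place, fix an extension of $\pp$ to the separable closure, a Frobenius element $\Fr_\pp$, and an inertia element $\sigma_\pp$ whose tame character is that generator.

A \emph{marking} of $\varphi$ is a tuple $(\pp_1,\dots,\pp_r)$ of primes of $K_0$ over special places whose degrees $d_1<\dots<d_r$ lie in distinct ranges. Put $\nu_i=\varphi(\sigma_{\pp_i})$, a nontrivial element of $N$.

By Theorem \ref{cheb} and regularity, $\Pic(K_0)/\ell$ is generated by the primes over $O(\log n)$ places of degree $O(\log n)$. Choose these places in terms of $\varphi^-$ alone. Let $S$ consist of them, of $\Sigma$, and of the unmarked ramified places of $\varphi$. Then $\#S=O(\log n)$, and the $S$-class group of $K_0$ has order prime to $\ell$.

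Let $K_1/K_0$ be generated by the $\ell$-th roots of the $S$-units, so that $[K_1:K]\le n^C$. Let $X_i$ be the set of primes of $K_0$ that have the same Frobenius in $K_1$ as $\pp_i$, and that lie over a place outside $S$ of degree $d_i$ with Frobenius $\tau$ in $F$. Theorem \ref{cheb} gives $|X_i|\ge q^{d_i}n^{-C}$. We call $X=\prod_iX_i$ a \emph{grid}.

By the \emph{ramification $\pp$} we mean the map from inertia at $\pp$ to $\Pi$ that sends $\sigma_\pp$ to the basis element $[1]$. Choose once and for all a base point $\pp^*$ in each set $X_i$. For each $\pp\in X_i$ choose a cocycle $\chi_\pp:\Gamma\to\Pi$ with ramification $\pp-\pp^*$ that is a coboundary at every place of $S$. It exists by Shapiro's lemma and class field theory, because the $S$-units have the same power residue symbols at $\pp$ and $\pp^*$.

Let $\pi_i:\Pi\to N$ be the equivariant map with $\pi_i([1])=\nu_i$. For $x\in X$ put
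\[
\varphi_x=\Big(\sum_i\pi_i(\chi_{x_i}-\chi_{\pp_i})\Big)\cdot\varphi .
\]
This moves the marked ramification from $\pp_i$ to $x_i$. It changes neither $\varphi^-$ nor the conjugacy classes of the restrictions at $S$. So $\varphi_x$ is rich and is marked by $x$, with the same degree, the same $S$ and $\nu_i$, and the same number of markings as $\varphi$. The set of marked rich homomorphisms is thus partitioned into grids.

Fix a grid. Let $\Gamma'$ be the Galois group over $K$ of the maximal pro-$\ell$ extension of $F$ unramified outside $S$ and the places under $\bigcup X_i$. Lift $\tau$ to an involution $\tilde\tau\in\Gamma'$. By regularity and the Burnside basis theorem, we can choose $O(\log n)$ elements $\gamma_j\in\Gamma'$ such that:
\begin{itemize}
\item together with any choice of one inertia generator over each place under $\bigcup X_i$, they topologically generate $\Gamma'$;
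\item they include generators of the image of $\Gamma_u$ for each $u\in S$.
\end{itemize}

\begin{definition}
The \emph{color} of $x\in X$ is the tuple of all $\varphi_x(\gamma_j)$ and all $\varphi_x(\Fr_{x_i})$. A color class $Y\subset X$ is \emph{large} if $|Y|\ge\exp(-n^{1/4})|X|$.
\end{definition}

There are at most $n^C$ colors, and $W(\varphi_x)$ is constant on each color class.

\section{Selmer groups on a grid}\label{sec:local}

In this section we fix a grid $X$ and a color class $Y$. We bound the proportion of $x\in Y$ for which a given cocycle survives one further descent.

\subsection{Selmer cocycles}
Realize $\rho$ over a finite extension $E/\Q_\ell$, with integers $\Oh$ and maximal ideal $\mm$. Let $\psi$ be the homomorphism on $\Gamma$ given by the action on $T_\ell A$, the $\ell$-adic cyclotomic character, and the degree map $\deg:\Gamma\to\Z_\ell$. Put $\GG=\psi(\Gamma)\times H$. For each $x$, the map $(\psi,\varphi_x):\Gamma'\to\GG$ is surjective.

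Let $T$ be the tensor product of $T_\ell A$ with a stable lattice in $\rho$. Put
\[
T^*=\Hom_\Oh(T,\Oh(1)),\qquad T'=T\otimes\Oh[\epsilon]/(\epsilon^2),
\]
where $\sigma$ acts on the last factor by $1+\deg(\sigma)\epsilon$. Let $V,V^*,V'$ be the corresponding $E$-vector spaces. A representation of $\GG$ is \emph{admissible} if it is a direct sum of $O(\log n)$ copies of these three. It becomes a Galois module through $(\psi,\varphi_x)$.

Let $V_0$ be admissible, and let $\Lambda\subset V_0$ be a $\GG$-stable $\Oh$-lattice. As for any abelian variety, $H^i(K_u,V_0)=0$ for all $i$ and $u$. Let $I\subset\Z_\ell[N]$ be the augmentation ideal. Since $V_0^N=0$ and $I/I^2\cong N$,
\begin{equation}\label{filt}
\ell^v\Lambda\subset I\Lambda,\qquad \ell I\subset I^2,\qquad I^{|N|}\subset\ell\,\Z_\ell[N].
\end{equation}
The Galois modules $I^k\Lambda/I^{k+1}\Lambda$ do not depend on $x$.

Every involution of $\Gamma'$ over $\tau$ acts as $-1$ on $V_0$ for all $x$, and trivially on $\mu_{\ell^\infty}$. We use this in two ways.

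\begin{enumerate}
\item[(S1)] At a place $u$ under $\bigcup X_i$, the image of $\Gamma_u$ contains such an involution. So a finite $\ell$-primary $\Gamma'$-module on which it acts as $-1$ has $H^0=H^2=0$ at $u$, and hence also $H^1=0$.
\item[(S2)] Every class with coefficients in a subquotient of $V_0$ has a unique \emph{normalized} cocycle on $\Gamma'$, meaning one with $y(\tilde\tau)=0$. Let $\Gamma_1\subset\Gamma'$ be the common kernel of $\psi$ and all $\varphi_x$. Then $[\sigma,\tilde\tau]\in\Gamma_1$ and $y([\sigma,\tilde\tau])=2y(\sigma)$. So a normalized cocycle takes all its values on $\Gamma_1$.
\end{enumerate}

A cocycle in a finite quotient of $\Lambda$ is \emph{Selmer at $x$} if its restriction to every $\Gamma_u$ lifts to a cocycle in $\Lambda$. At the places under $x$ this is automatic, by (S1). Away from $S$ and these places, it means that the cocycle is unramified. In particular Selmer cocycles factor through $\Gamma'$.

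Fix a normalized cocycle $\bar y:\Gamma'\to\Lambda/I\Lambda$, unramified outside $S$, whose values generate $\Lambda/I\Lambda$ over $\Oh$. Put
\[
Y_k=\{x\in Y\mid \bar y\text{ lifts to a cocycle in $\Lambda/I^k\Lambda$ that is Selmer at }x\}.
\]
Let $\BB$ be an $E$-vector space of symmetric $\GG$-equivariant forms $V_0\times V_0\to E(1)$. Define lattices
\[
\BB_k=\{B\in\BB\mid B(I^k\Lambda,\Lambda)\subset\Oh(1)\}.
\]

\begin{proposition}\label{step}
For $3\le k\le r$,
\[
|Y_{k+1}|\le[\BB_{k+1}:\BB_k]^{-1/[E:\Q_\ell]}\,|Y_k|+\exp(-n^{1/3})|X|.
\]
\end{proposition}

The proof occupies the rest of this section.

\subsection{The obstruction to lifting}
Fix a homomorphism $E/\Oh\to\Q_\ell/\Z_\ell$ whose kernel contains no nonzero $\Oh$-submodule. For $B\in\BB_{k+1}$, let $\langle\ ,\ \rangle$ be the resulting pairing with values in $\mu_{\ell^\infty}$. It vanishes on $I^i\Lambda\times I^j\Lambda$ when $i+j>k$. Cup products are taken with this pairing.

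Let $x\in Y_k$, and let $y$ be a Selmer lift of $\bar y$ to $\Lambda/I^k\Lambda$. Choose a cochain $\tilde y$ lifting $y$ to $\Lambda/I^{k+1}\Lambda$. Choose local cocycles $y_u$ lifting $y$ to $\Lambda/I^{k+1}\Lambda$ that come from $\Lambda$. Since $\Gamma$ has $\ell$-cohomological dimension $2$, there is a cochain $\varepsilon$ in $\mu_{\ell^\infty}$ with $d\varepsilon=d\tilde y\cup\bar y$. Define
\begin{equation}\label{CT}
f_B(x)=\sum_u\inv_u\big((\tilde y-y_u)\cup\bar y-\varepsilon\big)\in\tfrac1\ell\Z/\Z .
\end{equation}

\begin{lemma}\label{welldef}
The value $f_B(x)$ is independent of all choices and is additive in $B$. It vanishes for $x\in Y_{k+1}$.
\end{lemma}
\begin{proof}
Independence of $\varepsilon$ is global reciprocity. Let $y',\tilde y',y_u'$ be other choices. The cochain $\tilde y'-\tilde y$ has values in $I\Lambda/I^{k+1}\Lambda$, so we may take $\varepsilon'=\varepsilon+(\tilde y'-\tilde y)\cup y$. The term at $u$ then changes by $-\inv_u((y_u'-y_u)\cup y_u)$. This is zero, because both cocycles come from $\Lambda$ and $H^1(K_u,V_0)=0$. Additivity is clear. If $x\in Y_{k+1}$, take $\tilde y$ to be a Selmer cocycle, $y_u=\tilde y|_{\Gamma_u}$, and $\varepsilon=0$.
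\end{proof}

\subsection{Cubes and governing extensions}
The \emph{label} of a Selmer lift $y$ at $x$ is the tuple of all $y(\gamma_j)$ and all $y(\sigma_{x_i})$. It determines $y$. Note that $y(\sigma_{x_i})\in I\Lambda/I^k\Lambda$, since $\bar y$ is unramified outside $S$.

Fix the last $r-k$ coordinates. A \emph{$k$-cube} is a set $\{x^\omega\mid\omega\in\{0,1\}^k\}$ such that $x_i^0$ and $x_i^1$ lie over distinct places for each $i\le k$. Put $z_i=\pi_i(\chi_{x_i^1}-\chi_{x_i^0})$.

A function $\Phi:\{0,1\}^k\to\Lambda$ has a unique expansion $\sum_{J\subset[k]}\Phi_J\,\omega^J$, where $[k]=\{1,\dots,k\}$ and $\omega^J=\prod_{i\in J}\omega_i$. Its \emph{top coefficient} is $\Phi_{[k]}=\sum_\omega(-1)^{k-|\omega|}\Phi(\omega)$. Put
\[
\mathbf L=\{\Phi\mid \Phi_J\in I^{|J|}\Lambda\text{ for all }J\}.
\]
Let $\Gamma'$ act at the vertex $\omega$ through $(\psi,\varphi_{x^\omega})$. The action of $\sigma$ is its action at the vertex $0$, followed by $\prod_i(1+\omega_i(z_i(\sigma)-1))$. So $\mathbf L$ is stable. Let $\overline{\mathbf L}$ be its image among functions with values in $\Lambda/I^k\Lambda$.

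\begin{lemma}\label{closure}
Suppose that all vertices of a $k$-cube except $(1,\dots,1)$ lie in $Y$ and carry Selmer lifts of $\bar y$ to $\Lambda/I^k\Lambda$ with a given label. Then the last vertex does too, and the $2^k$ lifts form a cocycle $\Gamma'\to\overline{\mathbf L}$.
\end{lemma}
\begin{proof}
Up to a constant, each entry of the color is a sum of $N$-valued functions of at most two coordinates. Since $k\ge3$, the last vertex has the same color as the others.

Elements of $\overline{\mathbf L}$ have top coefficient zero, so restriction to the other vertices is injective on $\overline{\mathbf L}$. Consider the cocycle formed by the given lifts, and put $c_i=y(\sigma_{x_i})$. Its value is constant in $\omega$ on each $\gamma_j$ and on the inertia generators at the fixed coordinates. Its value is $c_i\omega_i$ on $\sigma_{x_i^1}$, is $c_i(1-\omega_i)$ on $\sigma_{x_i^0}$, and is zero on inertia at the other places under $\bigcup X_i$. All these values lie in $\overline{\mathbf L}$, so the whole cocycle does.

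Evaluation at the last vertex gives a lift of $\bar y$ with the given label, unramified where required. On $\Gamma_u$ for $u\in S$, both the action and the cocycle agree with those at the other vertices. So this lift is Selmer.
\end{proof}

Let $\cc$ be the $(k-1)$-cube formed by the first $k-1$ pairs. Pass to the quotient
\[
\mathbf M=\bigoplus_{J\subset[k]}(I^{|J|}\Lambda/I^{|J|+1}\Lambda)\,\omega^J
\]
of $\mathbf L$. Let $M_1$ be the submodule formed by the terms with $k\in J$, and put $M_0=\mathbf M/M_1$. The group $N$ maps $M_0$ to $M_1$ by $\nu\cdot m=(\nu-1)m\,\omega_k$. In the evident splitting of $\mathbf M$,
\[
\sigma(m_0,m_1)=(\sigma m_0,\ \sigma m_1+z_k(\sigma)\cdot\sigma m_0).
\]
The top coefficient of $\langle\Phi,\Phi'\rangle$ induces an equivariant pairing
\[
M_1\times M_0\to\mu_\ell,\qquad\langle m,m'\rangle=\sum_{J\ni k}\langle m_J,m'_{[k]\setminus J}\rangle .
\]
Define an equivariant pairing $M_0\times M_0\to\Pi^*$ by $\{m,m'\}=\langle\pi_k(-)\cdot m,m'\rangle$. It is \emph{alternating}, because $B$ is symmetric, $\ell$ is odd, and $\nu^{-1}-1\equiv-(\nu-1)\bmod I^2$.

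The cocycle of Lemma \ref{closure} projects to a cocycle $y_0:\Gamma'\to M_0$. Its values on generators show that it depends only on $\cc$ and the label. They also show that it is unramified outside the set $S'$ consisting of $S$ and the places under the $k-1$ pairs of $\cc$.

Let $\theta$ be the cup product of $y_0$ with itself under $\{\ ,\ \}$. On $\Gamma_u$ for $u\in S$, only the $J=\emptyset$ component of $y_0$ is nonzero, so $\theta$ vanishes there identically. At a place $u$ under $\bigcup X_i$, (S1) gives $y_0=da_u$ for a unique $a_u\in M_0$, and then $\theta=d\{a_u,y_0\}$. So $\theta$ is locally trivial on $S'$.

The $S'$-class group of $K_0$ has order prime to $\ell$. By Shapiro's lemma and Kummer theory, $H^2(\Gamma_{S'},\Pi^*)$ therefore injects into the sum of the local groups at $S'$. Hence $\theta=d\eta$ for a cochain $\eta:\Gamma_{S'}\to\Pi^*$. At each place $u$ under $\bigcup X_i$ we obtain a local cocycle
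\[
\eta_u=\eta-\{a_u,y_0\}.
\]
The $S'$-units of $K_0$ realize all valuations modulo $\ell$ over $S'\setminus S$. After changing $\eta$ by a global cocycle, we may thus assume that $\eta_u$ is unramified for $u\in S'\setminus S$. Fix such an $\eta$, depending only on $\cc$ and the label.

The identity $d\eta=\theta$ reads
\begin{equation}\label{heis}
\eta(\sigma\sigma')=\eta(\sigma)+\sigma\eta(\sigma')-\{y_0(\sigma),\sigma y_0(\sigma')\}.
\end{equation}
So $\eta$, $y_0$ and the Galois action together define a homomorphism from $\Gamma'$ to a finite group. We call the field it cuts out the \emph{governing extension} of $\cc$. Its degree is at most $\exp(2^k(\log n)^C)$. For $\sigma$ over $\tau$, put
\[
\xi_\cc(\sigma)=\big(\eta(\sigma)-\{(\sigma-1)^{-1}y_0(\sigma),\,y_0(\sigma)\}\big)([1])\in\mu_\ell\cong\tfrac1\ell\Z/\Z .
\]
By \eqref{heis}, the expression in parentheses is the $\eta$-coordinate that remains after conjugating the $y_0$-coordinate to zero. Hence $\xi_\cc$ is invariant under conjugation by elements fixing $K_0$.

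\begin{lemma}\label{gov}
In the situation of Lemma \ref{closure}, with a universal sign,
\[
\sum_\omega(-1)^{k-|\omega|}f_B(x^\omega)=\pm\big(\xi_\cc(\Fr_{x_k^1})-\xi_\cc(\Fr_{x_k^0})\big).
\]
\end{lemma}
\begin{proof}
We make the choices in \eqref{CT} at all vertices at once. Lift the cocycle in $\overline{\mathbf L}$ coefficient by coefficient, lifting zero to zero. This gives $\tilde y$, with image $(y_0,y_1)$ in $\mathbf M$. Choose local lifts coming from $\mathbf L$ as follows: constant in $\omega$ at $u\in S$, a coboundary at the places under the vertices of the cube, and unramified elsewhere. Write $(y_0,y_{1,u})$ for their images in $\mathbf M$.

The top coefficient of $d\tilde y$ is $dy_1+z_k\cup y_0$, and that of $\tilde y-y_u$ is $y_1-y_{1,u}$. Pairing a top coefficient with $\bar y$ is the same as pairing it with $y_0$. Put $\chi=\chi_{x_k^1}-\chi_{x_k^0}$. Then
\[
(dy_1+z_k\cup y_0)\cup y_0=d(y_1\cup y_0)+\chi\cup\theta=d(y_1\cup y_0-\chi\cup\eta).
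\]
By reciprocity we may use this primitive in place of the alternating sum of the cochains $\varepsilon$. The left side of the lemma becomes
\[
\sum_u\inv_u(\chi\cup\eta-y_{1,u}\cup y_0).
\]

For $u\in S$ we have $y_{1,u}=0$, while $\eta$ is a cocycle and $\chi$ is a coboundary on $\Gamma_u$. So this term vanishes. The terms at places where everything is unramified vanish too.

At the remaining places $(y_0,y_{1,u})=d(a_u,a_u')$ for some $a'_u\in M_1$, so $y_{1,u}=da_u'+z_k\cup a_u$. The term is then $\inv_u(\chi\cup\eta_u)$. Here $\eta_u$ is always unramified, and $\chi$ is ramified only under $x_k^1$ and $x_k^0$. The formula for the tame local pairing at these two places gives the result.
\end{proof}

\subsection{Equidistribution of the obstruction}
Call $B\in\BB_{k+1}$ \emph{degenerate} if
\begin{equation}\label{tree}
\big\langle(\nu_1'-1)\cdots(\nu_k'-1)\bar y(\sigma),\ \bar y(\sigma')\big\rangle
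\end{equation}
vanishes for all $\nu_i'\in N$ and all $\sigma,\sigma'\in\Gamma_1$.

\begin{lemma}\label{osc}
If $B$ is not degenerate, then $\big|\sum_{x\in Y_k}\ee(f_B(x))\big|\le\exp(-n^{1/3})|X|$.
\end{lemma}
\begin{proof}
\textbf{[Fixing labels]} For $x\in Y_k$, the labels of the Selmer lifts form a coset $\mathcal A(x)$ in a fixed abelian group of order at most $\exp((\log n)^C)$. For a coset $\mathcal A$, put $Z=\{x\in Y_k\mid\mathcal A\subset\mathcal A(x)\}$. We will show that
\begin{equation}\label{Zbound}
\Big|\sum_{x\in Z}\ee(f_B(x))\Big|\ll\exp(-n^{3/8}/4)\,|X| .
\end{equation}
There are at most $\exp((\log n)^C)$ cosets, and chains of cosets have length at most $(\log n)^C$. Downward induction on $\mathcal A$ then bounds the sum over $\{x\mid\mathcal A(x)=\mathcal A\}$, with a loss of $\exp((\log n)^C)$. Summing over $\mathcal A$ proves the lemma.

\textbf{[Cauchy--Schwarz]} Fix the last $r-k$ coordinates, and write $\pp$ for the $k$-th. Let $\mathcal E$ be the average of $1_Z\ee(f_B)$. Below we discard configurations in which two chosen primes lie over one place. These have proportion $O(q^{-\sqrt n/3})$.

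Apply \eqref{box} in the first $k-1$ coordinates for each $\pp$, and average over $\pp$. This bounds $|\mathcal E|^{2^{k-1}}$ by an average over $\cc=(x^0,x^1)$ and $\pp$. A cube $\cc$ contributes only if $\cc\times\{\pp_0\}\subset Z$ for some $\pp_0$. In that case, by Lemma \ref{closure}, we have $\cc\times\{\pp\}\subset Z$ as soon as $(x^\omega,\pp)\in Z$ for all $\omega\ne(1,\dots,1)$. Apply Lemma \ref{gov} with one fixed label from $\mathcal A$. The summand becomes
\[
t(\cc)\,\ee(\pm\xi_\cc(\Fr_\pp))\prod_{\omega\ne(1,\dots,1)}1_Z(x^\omega,\pp),
\]
where $|t(\cc)|\le1$, and $t(\cc)=0$ if $\cc$ does not contribute.

For fixed $x^0$ and $\pp$, each indicator is independent of some coordinate of $x^1$. A second application of \eqref{box}, now in $x^1$, removes the indicators. Thus $|\mathcal E|^{4^{k-1}}$ is bounded, up to the discarded terms, by the maximum of
\begin{equation}\label{last}
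\Big|\EE_{\pp\in X_k}\,\ee\Big(\sum_{\omega\in\{1,2\}^{k-1}}\pm\,\xi_{(x^0,x^\omega)}(\Fr_\pp)\Big)\Big| .
\end{equation}
Here the coordinates of $x^0,x^1,x^2$ lie over distinct places, and every cube $(x^0,x^\omega)$ contributes.

\textbf{[A commutator]} The expression \eqref{tree} is equivariant and is additive in each $\nu'_i$. The conjugates of each $\nu_i$ generate $N$. So we can make it nonzero with $\nu_k'=\nu_k$ and with $\nu_i'$ conjugate to $\nu_i$ for $i<k$. Choose a conjugate $\iota_i$ of $\sigma_{x_i^1}$ with $z_i(\iota_i)=\nu_i'$, where $z_i$ belongs to the cube $(x^0,x^1)$. Put
\[
\sigma''=[\iota_1,[\iota_2,\dots,[\iota_{k-1},\sigma]\dots]]\in\Gamma_1,\qquad \zeta=[\sigma'',\sigma'].
\]
For each cube in \eqref{last} we have $y_0(\sigma'')=\prod_i(\iota_i-1)\,y_0(\sigma)$. If $\omega\ne(1,\dots,1)$, some $\iota_i$ acts trivially on $M_0$, so this is zero. For $\omega=(1,\dots,1)$, it has the single component $\prod_{i<k}(\nu_i'-1)\bar y(\sigma)$, at $J=[k-1]$.

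By \eqref{heis}, $y_0(\zeta)=0$ and $\eta(\zeta)=-2\{y_0(\sigma''),y_0(\sigma')\}$. So left multiplication by $\zeta$ shifts the phase in \eqref{last} by $\pm2$ times \eqref{tree}. This is nonzero because $\ell$ is odd. Being a commutator of elements fixing $F$, the element $\zeta$ acts trivially on $FK_1$ and on constants.

\textbf{[Chebotarev]} Apply Theorem \ref{cheb} over $K_0$ to the compositum of $FK_1$ and the governing extensions. Its degree is at most $\exp(4^k(\log n)^C)$, and its branch locus has degree $O(n\log n)$. Up to $O(q^{d_k/2})$ primes, $X_k$ is defined by a degree and a Frobenius condition in $FK_1$. The main term vanishes because of $\zeta$. Since $d_k\ge\sqrt n$ and $4^k\le n^{1/8}$, we find that \eqref{last} is $O(q^{-\sqrt n/3})$. Taking $4^{k-1}$-th roots gives \eqref{Zbound}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
The degenerate forms are a subgroup $\BB'$ with $\BB_k\subset\BB'\subset\BB_{k+1}$. By (S2), $\bar y(\Gamma_1)$ generates $\Lambda/I\Lambda$ over $\Oh$. So a form $B$ with $\Oh B\subset\BB'$ lies in $\BB_k$. Multiplication by a $\Z_\ell$-basis of $\Oh$ therefore embeds $\BB_{k+1}/\BB_k$ in $(\BB_{k+1}/\BB')^{[E:\Q_\ell]}$.

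By Lemma \ref{welldef}, $|Y_{k+1}|$ is at most the average of $\sum_{x\in Y_k}\ee(f_B(x))$ over $B\in\BB_{k+1}/\BB_k$. Bound the degenerate terms by $|Y_k|$ and the others by Lemma \ref{osc}.
\end{proof}

\section{Global Selmer groups}\label{sec:global}

\subsection{Classes that survive many descents}
In this subsection and the next, $Y$ is a large color class, and $\PP$ and $\EE$ refer to a uniformly chosen $x\in Y$.

Let $T_0$ be a stable lattice in an admissible $V_0$. Let $\Sel(V_0/T_0)$ be the group of classes in $H^1(K,V_0/T_0)$ that are trivial at every place. Since $H^0(K,V_0/T_0)=0$, its $\mm^j$-torsion is the group of Selmer classes in $T_0/\mm^j$. It is a sum of copies of $E/\Oh$ and of finite cyclic $\Oh$-modules. Let $s_a(T_0)$ be the number of summands that are not killed by $\ell^a$, and write $s_a=s_a(T)$.

A Selmer cocycle is determined by its values on $O(\log n)$ elements, so $s_0=O(\log n)$. Moreover
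\begin{equation}\label{dual}
s_a(T^*)=s_a(T).
\end{equation}
Indeed, $H^1(K_u,T)$ is finite and $H^0(K_u,T)=0$. So the local condition $H^1(K_u,T)/\mm^j$ has the same order as $H^1(K_u,T)[\mm^j]=H^0(K_u,T/\mm^j)$. Its orthogonal complement is the local condition for $T^*/\mm^j$. By \eqref{GW}, the two Selmer groups have $\mm^j$-torsion of equal order for every $j$, which gives \eqref{dual}.

\begin{proposition}\label{deep}
Let $a,c\ge0$ and $h\ge1$ be integers with $|N|(a+c+v+h)\le r$. Put
\[
a^+=|N|(a+c+v+h)+c+v,\qquad\beta=\dim_E\BB .
\]
Consider the event that some normalized Selmer cocycle in $T_0/\ell^{a^+}$ has values whose $\Oh$-span contains the image of $\ell^cT_0$. Its probability is at most
\[
\ell^{-\beta h}\,\EE\big[\,|\Oh/\ell|^{(c+v)s_a(T_0)}\big]+\exp(-n^{1/4}).
\]
\end{proposition}
\begin{proof}
Consider the pairs $(\Lambda,\bar y)$ as in Section \ref{sec:local} with $\ell^cT_0\subset\Lambda\subset T_0$. There are at most $\exp((\log n)^C)$ of them. Let $R_k(x)$ be the number of pairs for which $x\in Y_k$. Put $k_1=|N|(a+c+v)$ and $k_2=k_1+|N|h$. By \eqref{filt}, we have $\BB_{k_2}\supset\ell^{-h}\BB_{k_1}$ for every $\Lambda$. Iterating Proposition \ref{step} and summing over pairs gives
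\[
\EE[R_{k_2}]\le\ell^{-\beta h}\,\EE[R_{k_1}]+\exp(-n^{1/4}).
\]

Suppose the event holds at $x$, with cocycle $y$. The span of the values of a cocycle is Galois stable, so its preimage $\Lambda\subset T_0$ is $\GG$-stable. The local lifts of $y$ take values in $\Lambda$, and $\ell^{a^+}T_0\subset I^{k_2}\Lambda$ by \eqref{filt}. The reduction of $y$ modulo $I\Lambda$ is unramified outside $S$, by (S1). Hence $R_{k_2}(x)\ge1$.

A pair counted by $R_{k_1}(x)$ gives a normalized Selmer cocycle in $T_0/\ell^{a+c+v}$. Since $\ell^{c+v}T_0\subset I\Lambda$, the reduction of this cocycle modulo $\ell^{c+v}$ determines $\Lambda$, by Nakayama's lemma, and then determines $\bar y$. These reductions lie in $\ell^a\cdot(\Sel(V_0/T_0)[\ell^{a+c+v}])$. This group has order at most $|\Oh/\ell|^{(c+v)s_a(T_0)}$, which bounds $R_{k_1}(x)$.
\end{proof}

Put $m_*=2$ if $\rho$ is orthogonal, and $m_*=1$ otherwise. Put $h=\lfloor\kappa'\log n\rfloor$, where $\kappa'>0$ is small in terms of $\kappa$, $|N|$ and $E$. It is chosen so that the three applications of Proposition \ref{deep} below are permitted.

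\begin{proposition}\label{tail}
There is an integer $a_2\le3|N|^2h$ such that $\PP[s_{a_2}\ge m]\le\ell^{-hm^2/5}$ for all $m\ge m_*$.
\end{proposition}
\begin{proof}
We may assume $m=O(\log n)$. The representation $V$ of $\GG$ is absolutely irreducible, and $V\cong V^*$ exactly when $\rho$ is self-dual. We choose $T_0$ and $\BB$ as follows.
\begin{itemize}
\item If $\rho$ is not self-dual, take $T_0=T^m\oplus(T^*)^m$. The evaluation pairings, made symmetric, give $\beta=m^2$.
\item If $\rho$ is symplectic, then $V$ carries a symmetric form. Take $T_0=T^m$, with $\beta=m(m+1)/2$.
\item If $\rho$ is orthogonal, then $V$ carries an alternating form. Take $T_0=T^m$, with $\beta=m(m-1)/2$.
\end{itemize}
In all cases $\beta\ge m^2/4$, and $s_a(T_0)\le2ms_a$ by \eqref{dual}.

By Burnside's theorem there is a constant $c_0$ such that the image of $\Oh[\GG]$ contains $\ell^{c_0}\End(T)$. In the first case we can also arrange that it contains $\ell^{c_0}(\End(T)\times\End(T^*))$.

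Suppose that $s_{a^+}\ge m$. Then there are $m$ normalized Selmer cocycles in $T/\ell^{a^+}$ that are linearly independent modulo $\mm$, and the same is true for $T^*$. By independence, the values of the combined cocycle generate $T_0/\ell^{a^+}$ over the endomorphism ring just described. Their $\Oh$-span is $\GG$-stable, so it contains the image of $\ell^{c_0}T_0$. Proposition \ref{deep} with $c=c_0$ gives
\begin{equation}\label{rec}
\PP[s_{a^+}\ge m]\le\ell^{-hm^2/4}\,\EE[\ell^{C_1ms_a}]+\exp(-n^{1/4})
\end{equation}
for a constant $C_1$.

Apply \eqref{rec} with $a=0$, and call the resulting level $a_1$. Since $s_0=O(h)$, we get $\PP[s_{a_1}\ge m]\le\ell^{-m^2}$ for all $m$ larger than some constant. Therefore $\EE[\ell^{C_1ms_{a_1}}]\le\ell^{C_2m^2}$ for all $m\ge1$, with $C_2$ independent of $n$. Now apply \eqref{rec} with $a=a_1$, and call the resulting level $a_2$. For large $n$ this proves the proposition.
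\end{proof}

\subsection{Relating Selmer groups and $L$-functions}
Fix $x$, and let $S_x$ consist of $S$ and the places under $x$. Put $\mathcal H=H^1((\PP^1\setminus S_x)_{\overline\F_q},V)$. By Grothendieck's formula, $r(\rho,\varphi_x)$ is the algebraic multiplicity of $1$ as an eigenvalue of Frobenius on $\mathcal H$. The removed places do not contribute, because the local cohomology of $V$ vanishes. The eigenspace itself is $H^1(\Gamma_{S_x},V)$, whose dimension is the corank of $\Sel(V/T)$.

\begin{proposition}\label{class}
We have $\PP[r(\rho,\varphi_x)\ne r_{\min}(\rho,\varphi_x)]=O(n^{-\alpha_2})$, where $\alpha_2>0$ depends only on $G$ and $g$.
\end{proposition}
\begin{proof}
If $s_{a_2}=0$, then $r(\rho,\varphi_x)=0$. So Proposition \ref{tail} suffices unless $\rho$ is orthogonal. In that case, by the functional equation and Proposition \ref{tail}, it remains to bound the probability that $s_{a_2}\le1$ and $r(\rho,\varphi_x)\ge2$.

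\textbf{[Comparing $T$ and $T'$]} The sequence $0\to T\to T'\to T\to0$ gives an inclusion
\[
\Sel(V/T)\subset\mathcal K:=\ker\big(\Sel(V'/T')\to\Sel(V/T)\big).
\]
We claim that the quotient is killed by $\ell^{c_1}$ for a constant $c_1$. The kernel of $H^1(K_u,V/T)\to H^1(K_u,V'/T')$ consists of cup products with the unramified class $\deg$. So it lies in the Frobenius coinvariants of $(V/T)^{I_u}$, where $I_u$ is the inertia group. Since $\Fr_u-1$ is invertible on $V^{I_u}$, these coinvariants are a quotient of $(V/T)^{I_u}$ modulo its divisible part. That group is killed by $|H|$ if $u\notin\Sigma$. For $u\in\Sigma$ there are only finitely many possibilities for the tame homomorphism $\varphi_x|_{I_u}$. This proves the claim.

If a module is an extension of two others, the number of its summands not killed by $\ell^{a+a'}$ is at most the sum of the corresponding numbers for $\ell^a$ and $\ell^{a'}$ in the two pieces. Hence, for every $x$,
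\begin{equation}\label{sprime}
s_{2a_2+c_1}(T')\le2s_{a_2}.
\end{equation}

\textbf{[A Jordan block gives a cocycle]} Suppose that $s_{a_2}\le1$ and $r(\rho,\varphi_x)\ge2$. Then Frobenius has a single Jordan block for the eigenvalue $1$ on $\mathcal H$, of size at least $2$. So $H^1(\Gamma_{S_x},V')$ has dimension $2$ and surjects onto $H^1(\Gamma_{S_x},V)$.

The module $H^1(\Gamma_{S_x},T)$ is free on one generator $y$, which is nonzero modulo $\mm$. Let $\mm^iy$ be the image of $H^1(\Gamma_{S_x},T')$. Tensoring with $E/\Oh$ shows that $\mathcal K$ contains $E/\Oh\oplus\Oh/\mm^i$. Since $s_{a_2}\le1$, the claim gives $\ell^{a_2+c_1}\in\mm^i$. So there is a normalized cocycle in $T'$ that reduces to $\ell^{a_2+c_1}y$.

The geometric monodromy of $V$ is absolutely irreducible. After enlarging $c_0$, the image of $\Oh[\GG]$ therefore contains $\ell^{c_0}\End(T)\otimes\Oh[\epsilon]/(\epsilon^2)$. An ideal of $\Oh[\epsilon]/(\epsilon^2)$ that contains an element with constant term $\ell^{a_2+c_1}$ also contains $\ell^{2(a_2+c_1)}$. Hence the span of the values of our cocycle contains $\ell^cT'$, where $c=2(a_2+c_1)+c_0$. The cocycle is Selmer modulo every power of $\ell$.

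\textbf{[Such cocycles are rare]} The space $V'$ has a nonzero symmetric invariant form, namely the product of the alternating forms on $V$ and on $E[\epsilon]/(\epsilon^2)$. We apply Proposition \ref{deep} with $T_0=T'$, $\beta=1$, $a=2a_2+c_1$, and the above $c$. By \eqref{sprime} and Proposition \ref{tail}, the expectation there is at most $\ell^{C_3h}$, where the integer $C_3$ depends only on $|N|$ and $E$. Using $(C_3+1)h$ in place of $h$, we find that the event has probability $O(\ell^{-h})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call $\varphi$ \emph{exceptional} if $r(\rho,\varphi)\ne r_{\min}(\rho,\varphi)$. This depends only on the projection of $\varphi$ to $H$. By Propositions \ref{regular} and \ref{weights}, the number of exceptional elements of $\FF_n(G)$ is at most
\[
O\big(q^nn^{b-1}(n^{-\delta/2}+n^{2\delta-\alpha_1})\big)+\sum_{\substack{\varphi:\Gamma\to H\\ \text{rich and exceptional}}}W(\varphi).
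\]

Distribute the weight $W(\varphi)$ equally among the markings of $\varphi$. The resulting weight is constant on each color class of each grid. By Propositions \ref{class} and \ref{weights}(3), the large classes contribute $O(q^nn^{b-1+2\delta-\alpha_2})$. The other classes make up a proportion at most $n^C\exp(-n^{1/4})$ of each grid. By Proposition \ref{weights}(1) and Theorem \ref{LL}(1), they contribute $O(q^nn^C\exp(-n^{1/4}))$.

Take $\delta=\min(\alpha_1,\alpha_2,1)/5$. The number of exceptional elements is then $O(q^nn^{b-1-\delta/2})$. Since $\#\FF_n(G)\gg q^nn^{b-1}$ by Theorem \ref{LL}(2), the theorem holds with $\alpha=\delta/2$.
\end{proof}

\end{document}
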